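\documentclass{article}
\usepackage{amsmath,amssymb}
\def\qed{\hfill$\Box$}
\newcommand{\PP}{{\bf P}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\huge {\bf Forcing a Lefschetz element:\\ the Eisenbud-Harris conjecture\\[.08in] in large codimension}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
ABSTRACT. Eisenbud and Harris conjectured in 1982 that a curve of degree $d\geq 2r+2\alpha-1$ in $\PP^r$, whose genus exceeds an explicit number $\pi_\alpha(d,r)$, lies on a surface of degree at most $r+\alpha-2$. We prove this whenever $r\geq 6\alpha^2$. As a result, for each $\alpha$ only finitely many pairs $(d,r)$ remain undecided.\\
In the same range we obtain the corresponding extension of Castelnuovo's lemma: if $d\geq 2n+2\alpha+1$ points of $\PP^n$ in symmetric position impose at most $2n+\alpha$ conditions on quadrics, then they lie on a curve of degree at most $n+\alpha-1$. The curve is constructed from an auxiliary module, whose Hilbert function forces multiplication by a general linear form to be bijective in some degree.

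\bigskip

Let $Y\subset \PP^r$ be a reduced, irreducible, nondegenerate complex curve of degree $d$ and arithmetic genus $g$. Castelnuovo bounded $g$ in terms of $d$ and $r$, and showed that, for $d\geq 2r+1$, the curves of maximal genus lie on surfaces of degree $r-1$. In $[EH]$, Chapter 3, Eisenbud and Harris refined his bound to a sequence of numbers $\pi_\alpha(d,r)$, recalled below. In the range $1\leq\alpha\leq r-3$, their conjecture reads:

\begin{center}
{\it If $d\geq 2r+2\alpha-1$ and $g>\pi_\alpha(d,r)$,\\ then $Y$ lies on a surface of degree at most $r+\alpha-2$.}
\end{center}

They proved it for $\alpha=1$. They also proved it for all $\alpha$ when $d$ is at least a certain number $d_0(r)$, equal to $2^{r+1}$ for $r\geq 8$ ($[EH]$, Theorem 3.22). The main difficulty is to place a general hyperplane section of $Y$ on a curve of low degree, knowing only its Hilbert function; see $[EGH]$. Further cases were treated by Ciliberto $[Ci]$ and by Petrakiev $[Pe]$. The latter paper, which uses Gr\"obner bases and the symmetric position of the hyperplane section, is the closest to ours. As far as we know, the conjecture was available in its full range of degrees only for the first few values of $\alpha$.

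In this note we prove the conjecture for every $\alpha$ and every $d$, provided that $r\geq 6\alpha^2$ (Theorem 12). We do not settle the finitely many pairs $(d,r)$ that are left for each $\alpha$.

Our starting point is the method of Migliore and Zanello $[MZ]$. They showed that a Hilbert function alone can force the Weak Lefschetz Property, by playing Green's restriction theorem against the exact sequence of multiplication by a linear form. It is known that maximal rank, together with two equal consecutive values of the Hilbert function of an artinian reduction, places a set of points on a curve (see $[BGM]$ and $[AM]$). This cannot be applied to our points directly, since their Hilbert function may reach $d$ already in degree 3.

We therefore change the polynomial ring. The new variables will be a few of the linear {\it relations} among the conditions that the points impose on forms. Over these variables, a suitable space of linear forms generates a module whose artinian reduction stays small for many degrees, and to that module the argument of $[MZ]$ applies. To select the space we borrow from additive combinatorics, namely from Hamidoune's isoperimetric method $[Ha]$ and Petridis's proof of Pl\"unnecke's inequality $[Pd]$. Linear versions of such arguments appear in $[BSZ]$ and $[MiZ]$.

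\medskip
We begin with the notation and the classical facts on which the proofs rest.

\head{Definition-Remark 1.} Let $\alpha\geq 1$ and $n=r-1$. Write $d-1=m(n+\alpha)+\epsilon$ with $0\leq \epsilon<n+\alpha$, and assume that $m\geq 1$. Put
$$\mu=\max\left\{0,\left\lfloor \frac{\alpha+\epsilon-n+1}{2}\right\rfloor\right\},\qquad \pi_\alpha(d,r)={m\choose 2}(n+\alpha)+m(\epsilon+\alpha)+\mu .$$
Define $h_\alpha(j)=j(n+\alpha)+1-\alpha$ for $1\leq j\leq m$, $h_\alpha(m+1)=d-\mu$, and $h_\alpha(j)=d$ for $j>m+1$. Then $\mu\leq\alpha$ and $\pi_\alpha(d,r)=\sum_{j\geq 1}(d-h_\alpha(j))$.

\head{Definition-Remark 2.} Let $k$ be a field of characteristic zero, $K$ its algebraic closure, and $G$ the Galois group of $K/k$. A finite set $\Gamma\subset\PP^n(K)$ is in {\it symmetric position} if $G$ preserves it and acts on it as the full symmetric group. Any subset of $\Gamma$ is then in symmetric position over a finite extension of $k$.

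The group $G$ acts semilinearly on the algebra $K^\Gamma$ of functions on $\Gamma$. We call a $K$-subspace {\it stable} if $G$ preserves it. By Galois descent, the fixed vectors of a stable subspace span it and are Zariski dense in it. A nonzero fixed vector vanishes nowhere, so it is a unit. We write $VW$ for the span of the products of elements of $V$ and $W$, and $V^\perp$ for the orthogonal of $V$ under the pairing $\sum_{p\in\Gamma} f(p)f'(p)$.

A space $V$ of functions on a finite set is {\it uniform} if it restricts isomorphically to every subset of $\dim V$ points. Stable subspaces are uniform, since one such subset exists and $G$ permutes the subsets of that size transitively.

Dehomogenizing by a linear form over $k$ with no zeros on $\Gamma$, the forms of degree $j$ give a stable subspace $R_j\subset K^\Gamma$. We have $R_iR_j=R_{i+j}$, and $h_\Gamma(j)=\dim R_j$ is the Hilbert function of $\Gamma$.

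\head{Theorem 3} (Green). {\it Let $I$ be a homogeneous ideal of a polynomial ring $S$ over $K$, let $L$ be a general linear form, and let $i\geq1$. If $\dim (S/I)_i\leq i$, then $(S/(I,L))_i=0$.}

\head{Proof.} The upper bound of $[Gr]$, Theorem 1 is zero in this range; compare the proof of $[MZ]$, Theorem 5.\qed

\head{Theorem 4} (Castelnuovo, Harris). {\it i). Over an algebraically closed field of characteristic zero, a general hyperplane section of a reduced, irreducible, nondegenerate curve is a reduced set of points in linearly general position in the hyperplane.

ii). Let $Y$ be as above, and let $\Gamma$ be its section by the generic hyperplane $\sum a_ix_i=0$, defined over $k={\bf C}(a_0,\dots,a_r)$. Then $\Gamma$ spans the hyperplane, it is in symmetric position, and $g\leq \sum_{j\geq 1}(d-h_\Gamma(j))$.}

\head{Proof.} See $[ACGH]$, Chapter III, Sections 1 and 2, and $[EH]$, Chapter 3.\qed

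\head{Lemma 5} (Castelnuovo). {\it Let $V$ and $W$ be nonzero spaces of functions on a finite set $Z$. If $V$ is uniform and $W$ has no common zero, then}
$$\dim VW\geq \min\{|Z|,\ \dim V+\dim W-1\}.$$

\head{Proof.} Choose a subset $I$ to which $W$ restricts isomorphically, and a set $J$ of $\min\{\dim V-1,|Z|-|I|\}$ further points. For $p\in I$, multiply an element of $V$ vanishing on $J$ by an element of $W$ vanishing on $I\setminus\{p\}$, both nonzero at $p$. For $p\in J$, multiply an element of $V$ vanishing on $J\setminus\{p\}$ by any element of $W$, again both nonzero at $p$. The values of these products on $I\cup J$ form an invertible triangular matrix.\qed

\medskip
The next four lemmas share the following setting. We fix integers $\gamma\geq 0$, $n$ and $N$ with
\begin{equation}\label{num}
\kappa=2\gamma+1,\qquad n\geq \kappa(\kappa+\gamma)+2,\qquad N\geq 2n+2+\kappa ,
\end{equation}
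a set $\Gamma$ of $N$ points in symmetric position, and stable subspaces $C,D\subset K^\Gamma$ with
\begin{equation}\label{set}
\dim C=n+1,\qquad \dim D=\gamma+2,\qquad 1\in D,\qquad \dim CD\leq n+1+\kappa .
\end{equation}
For a subspace $V\subset K^\Gamma$, put $\partial V=\dim VD-\dim V$. This number does not change if $V$ is multiplied by a unit. From $(U+V)D=UD+VD$ and $(U\cap V)D\subset UD\cap VD$ we get
\begin{equation}\label{sub}
\partial(U+V)+\partial(U\cap V)\leq \partial U+\partial V.
\end{equation}
Also, by Lemma 5,
\begin{equation}\label{low}
\partial V\geq \gamma+1\quad\mbox{if $V$ has no common zero and } \dim V\leq N-\gamma-1.
\end{equation}

Our first task is to find a module with a Lefschetz element in one degree. Given $X\subset C$, set $M_{-1}=0$, $M_i=XD^i$ and $Q_i=M_i/M_{i-1}$. Then $Q=\bigoplus_{i\geq 0} Q_i$ is a graded module over the polynomial ring ${\rm Sym}\,D$, generated in degree zero.

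\head{Lemma 6.} {\it There is a chain of stable subspaces $C=X_0\supset X_1\supset\dots\supset X_s=X$, with $\dim X_{i-1}/X_i\leq\kappa$, $\partial X_i\leq\kappa$ and $\dim X\geq\kappa+2$, for which the following holds. For some fixed vector $t\in D$ and some $j$ with $1\leq j\leq\kappa+\gamma$, the map $\cdot t:Q_{j-1}\to Q_j$ is surjective, the map $\cdot t:Q_j\to Q_{j+1}$ is bijective, and $0<\dim Q_j\leq \kappa$.}

\head{Proof.} If $X_i$ has a stable subspace of codimension at most $\kappa$ with a smaller value of $\partial$, call it $X_{i+1}$; otherwise stop. Since $n+1>(\gamma+1)\kappa$, the spaces produced in the first $\gamma+1$ steps would all be nonzero. As $\partial C\leq 2\gamma+1$, inequality (\ref{low}) shows that we stop after at most $\gamma$ steps. Hence $\dim X\geq n+1-\gamma\kappa\geq\kappa+2$, and
\begin{equation}\label{min}
\partial X'\geq\partial X\quad\mbox{for every stable $X'\subset X$ of codimension at most $\kappa$.}
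\end{equation}

We claim that $\partial M_i\leq\kappa$ for all $i\geq0$. Choose a basis $1,z_1,\dots,z_{\gamma+1}$ of $D$ made of fixed vectors. List the monomials in the $z$'s by nondecreasing degree, as $u_1=1,u_2,\dots$, and put $U_l=u_1X+\dots+u_lX$. Write $u=u_{l+1}$ as $zu'$, where $z$ is one of the $z$'s and $u'$ is an earlier monomial. Then $U_l\cap uX$ contains $u'(X\cap zX)$. The latter space has dimension at least $\dim X-\kappa$, because $X+zX\subset XD$. So (\ref{min}) applies to $u^{-1}U_l\cap X$, and gives $\partial(U_l\cap uX)\geq\partial (uX)$. By (\ref{sub}), $\partial U_{l+1}\leq\partial U_l$. Each $M_i$ is one of the $U_l$, and the claim follows.

Put $b_i=\dim Q_i$, so that $b_{i+1}=\partial M_i$. For $i\leq\kappa+\gamma$, the claim and (\ref{num}) give $\dim M_i\leq n+1+\kappa(\kappa+\gamma)<2n$. Using (\ref{low}), we obtain
\begin{equation}\label{range}
\gamma+1\leq b_i\leq 2\gamma+1\qquad\mbox{for }1\leq i\leq\kappa+\gamma+1.
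\end{equation}

Now filter $Q$ by adjoining the vectors of a basis of $Q_0$ one at a time. The successive quotients are cyclic modules generated in degree zero, and each has dimension at most $b_\kappa\leq\kappa$ in degree $\kappa$. By Theorem 3, multiplication by a general $t\in D$ is surjective onto the degree $\kappa$ part of each of them, and hence onto $Q_\kappa$. By density, we may take $t$ to be fixed. Since $Q/tQ$ is generated in degree zero, it vanishes in all degrees $\geq\kappa$.

The exact sequences $Q_{i-1}\stackrel{\cdot t}{\longrightarrow}Q_i\longrightarrow (Q/tQ)_i\longrightarrow 0$ now show that $b_\kappa\geq b_{\kappa+1}\geq\dots\geq b_{\kappa+\gamma+1}$. By (\ref{range}), these $\gamma+2$ integers take at most $\gamma+1$ values. Thus $b_j=b_{j+1}$ for some $j$ with $\kappa\leq j\leq\kappa+\gamma$, and this $j$ has the required properties.\qed

\medskip
Since $D$ is uniform and $\dim D\geq2$, evaluation embeds $\Gamma$ as a spanning subset of the projective space $\PP(D^*)$ whose linear forms are the elements of $D$. The image lies in the affine chart ${\bf A}^{\gamma+1}$ given by the element $1\in D$.

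Suppose that $B\subset\PP(D^*)$ is an irreducible curve containing $\Gamma$ in its smooth locus. Let $F$ be its function field, $\cO\subset F$ the ring of functions regular at all points of $\Gamma$, and $\ev:\cO\to K^\Gamma$ the evaluation map. We regard $D$ also as the subspace of $\cO$ formed by the affine linear functions. We say that a subspace $V\subset C$ {\it lifts} to $B$ if there is a subspace $\widetilde V\subset\cO$ such that $\ev(\widetilde V)=V$ and $\ev$ is injective on $\widetilde VD$.

The following lemma is a module version of the results of $[BGM]$ and $[AM]$ mentioned above. Its commuting operators are modeled on flat extension theorems such as that of $[LM]$.

\head{Lemma 7.} {\it There is an irreducible curve $B\subset\PP(D^*)$ of degree at most $\kappa$, containing $\Gamma$ in its smooth locus, to which the space $X$ of Lemma 6 lifts.}

\head{Proof.} Let $j$ and $t$ be as in Lemma 6, and put $b=\dim Q_j$. Let $\cM$ be the cokernel of the $K[T]$-linear map
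$$K[T]\otimes M_{j-1}\longrightarrow K[T]\otimes M_j,\qquad 1\otimes f\longmapsto T\otimes f-1\otimes tf.$$
The function $t$ is not constant, because constants act as zero on $Q$. So, for each $\lambda\in K$, the function $\lambda-t\in D$ has at most $\gamma+1$ zeros. A nonzero element of the uniform space $M_{j-1}$ has fewer than $2n$ zeros. Therefore $\lambda-t$ is injective on $M_{j-1}$ for every $\lambda$, and $\cM$ is a free $K[T]$-module of rank $b$.

For $i\geq j$, let $\cM_i$ be the image of $K[T]_{\leq i-j}\otimes M_j$ in $\cM$. It is spanned by $M_j$ and the elements $T^af$, where $1\leq a\leq i-j$ and $f$ runs over a basis of $M_j$ modulo $M_{j-1}$. Hence
\begin{equation}\label{hilb}
\dim\cM_i\leq\dim M_j+(i-j)b.
\end{equation}
Substituting $t$ for $T$ defines a map $\theta:\cM\to K^\Gamma$. By Lemma 6, $\theta(\cM_{j+1})=M_{j+1}$ has dimension $\dim M_j+b$. So $\theta$ identifies $\cM_{j+1}$ with $M_{j+1}$.

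For $z\in D$, extend the multiplication map $z:M_j\to M_{j+1}=\cM_{j+1}$ linearly over $K[T]$. If $f\in M_{j-1}$, then $T(zf)$ and $z(tf)$ both lie in $\cM_{j+1}$ and have the same image under $\theta$, so they are equal. Thus $z$ defines an endomorphism of $\cM$, with $z\cM_i\subset\cM_{i+1}$. Any two of these endomorphisms commute on $M_{j-1}$, and $M_{j-1}$ generates $\cM$ because $M_j=M_{j-1}+tM_{j-1}$. Hence they commute on $\cM$. The element $1$ acts as the identity, and $t$ acts as $T$. In this way $\cM$ becomes a module over the coordinate ring of ${\bf A}^{\gamma+1}$, and $\theta$ is linear over that ring.

As $\cM$ is finite and free over $K[T]$, all its associated primes define curves. Let $B_1,B_2,\dots$ be their projective closures, and let $\ell_1,\ell_2,\dots$ be the lengths of $\cM$ at their generic points. By (\ref{hilb}), the graded ${\rm Sym}\,D$-module $\bigoplus_{i\geq j}\cM_i$ has multiplicity at most $b$. Therefore
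\begin{equation}\label{mult}
\sum_a \ell_a\deg B_a\leq b\leq 2\gamma+1.
\end{equation}

These curves cover $\Gamma$, since $\theta$ is nonzero at every point of $\Gamma$. They are permuted by $G$, since $t$ is fixed and the $M_i$ are stable. A nonempty proper subset of $\Gamma$ has at least $N>\kappa$ conjugates, so each $B_a$ that meets $\Gamma$ contains all of $\Gamma$. Such a curve is nondegenerate, and has degree at least $\gamma+1$. By (\ref{mult}), there is exactly one such curve $B$, and its length is 1. It is preserved by $G$, and it has at most ${\kappa-1\choose 2}<N$ singular points. By transitivity, it is smooth at every point of $\Gamma$.

Localize $\cM$ at $\Gamma$. Its only remaining associated prime is that of $B$, with length 1. So the localization is a torsion-free module of rank one over the principal ideal domain $\cO$. The map $\theta$ extends to it, and sends a generator to a unit of $K^\Gamma$. After rescaling the generator, we may identify the localization with $\cO$ so that $\theta=\ev$. Let $\widetilde X$ be the image of $X\subset M_j$ in $\cO$. Then $\widetilde XD$ is the image of $XD\subset M_{j+1}$, and $\ev$ is injective on it.\qed

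\medskip
We now fix this curve $B$, and climb back along the chain from $X$ to $C$. For a nonzero finite-dimensional subspace $\widetilde V\subset F$, let $\deg\widetilde V$ be the degree of the least divisor $\Delta$ on the normalization of $B$ such that $\widetilde V\subset L(\Delta)$. The next lemma, which is Castelnuovo's argument once more, keeps this degree under control.

\head{Lemma 8.} {\it Let $V\subset C$ lift to $\widetilde V$. If $v=\dim V\geq\kappa+2$ and $\partial V\leq\kappa$, then $\deg\widetilde V\leq v-1+\gamma$.}

\head{Proof.} We have $\dim\widetilde VD\leq v+\kappa<2v$, so $\widetilde V\cap z\widetilde V\neq0$ for every nonzero $z\in D$. Hence $D$ lies in the field generated by the ratios of elements of $\widetilde V$, and the map defined by $\widetilde V$ is birational.

Take a general $f\in\widetilde V$, and let $Z={\rm div}f+\Delta$. This is a set of $e=\deg\widetilde V\geq v-1$ distinct points, away from $\Delta$ and from the poles of $D$. By Theorem 4, i), the space $\widetilde V|_Z$ is uniform of dimension $v-1$. The space $D$ restricts injectively to $Z$, because $e>\kappa\geq\deg B$. Since $fD$ vanishes on $Z$, Lemma 5 gives
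$$v+2\gamma+1\geq\dim\widetilde VD\geq\gamma+2+\min\{e,\ v+\gamma\}.$$
It follows that $e\leq v-1+\gamma$.\qed

\head{Lemma 9.} {\it The space $C$ lifts to $B$, and $\deg \widetilde C\leq n+\gamma$.}

\head{Proof.} By Lemmas 7 and 8, it is enough to show that if $V=X_i$ lifts, then so does $V'=X_{i-1}$. Choose fixed vectors $c_1,\dots,c_q$ forming a basis of $V'$ modulo $V$, where $q\leq\kappa$. Consider the space of relations
$${\cal R}=\Big\{(w_1,\dots,w_q)\in D^{\oplus q}\ :\ \sum_a w_ac_a\in VD\Big\}.$$

We claim that $\cal R$ spans $F^q$ over $F$. Otherwise there are $f_1,\dots,f_q\in F$, not all zero, with $\sum w_af_a=0$ for all elements of $\cal R$. Then the rules $\psi(VD)=0$ and $\psi(zc_a)=zf_a$, for $z\in D$, define a $K$-linear map $\psi:V'D\to F$. Put $U=\psi(V')\neq0$ and $W=V'\cap\ker\psi$. We have $\psi(V'D)=UD$ and $WD\subset\ker\psi$, whence
$$\partial V'\geq\partial W+(\dim UD-\dim U).$$
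Since $W\supset V$, the first term is at least $\gamma+1$ by (\ref{low}). So is the second, as one sees by adding orders of vanishing at a smooth point of $B$. This contradicts $\partial V'\leq 2\gamma+1$, and proves the claim.

The space $\cal R$ is stable, so it contains $q$ fixed vectors that are independent over $F$. They are the rows of a matrix $(w_{la})$, whose determinant $\delta\in\cO$ is nonzero and has at most $q\kappa<N$ zeros on $\Gamma$. Then $\ev(\delta)$ is a nonzero fixed vector, and therefore $\delta$ is a unit of $\cO$.

Write $\sum_a w_{la}c_a=\ev(y_l)$ with $y_l\in\widetilde VD$, and solve the system $\sum_a w_{la}\widetilde c_a=y_l$ in $\cO$. The solution satisfies $\ev(\widetilde c_a)=c_a$. Let $\widetilde V'$ be spanned by $\widetilde V$ and the $\widetilde c_a$. By Cramer's rule, $\delta\,\widetilde V'D\subset\widetilde VD^{q+1}$, where the product is taken in $\cO$.

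The spaces $\widetilde V$ and $D$ have neither poles nor common zeros on $\Gamma$. So, by Lemma 8 and (\ref{num}), the number of zeros on $\Gamma$ of a nonzero element of $\widetilde VD^{q+1}$ is at most
$$\deg\widetilde V+(q+1)\deg B\leq n+\gamma+(\kappa+1)\kappa<N.$$
Hence $\ev$ is injective on $\widetilde V'D$, and $V'$ lifts.\qed

\medskip
We can now show that a single small step in the Hilbert function, in any degree, forces a set of points onto a curve.

\head{Theorem 10.} {\it Let $\Gamma$ be a set of $d$ points in symmetric position spanning $\PP^n$, with Hilbert function $h$. Let $\gamma\geq0$ and $n\geq(2\gamma+1)(3\gamma+1)+2$. Suppose that, for some $j\geq1$,
$$h(j+1)-h(j)\leq n+\gamma\qquad\mbox{and}\qquad h(j+1)\leq d-\gamma-2.$$
Then $\Gamma$ lies on an irreducible curve of degree at most $n+\gamma$, which is a component of the intersection of the quadrics containing $\Gamma$.}

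\head{Proof.} By Lemma 5, $h(j+1)-h(j)\geq n$. After lowering $\gamma$, we may thus assume that $h(j+1)-h(j)=n+\gamma$. Choose a subset $\Gamma'\subset\Gamma$ of
$$N=h(j+1)+\gamma+2\geq 2n+2\gamma+3$$
points, and work over a finite extension of $k$ over which $\Gamma'$ is in symmetric position. By uniformity, $R_1$, $R_j$ and $R_{j+1}$ restrict injectively to $\Gamma'$.

In $K^{\Gamma'}$, let $C=R_1$ and $D=R_{j+1}^\perp$. Then $\dim D=\gamma+2$ and $CD\subset R_j^\perp$, so that
$$\dim CD\leq N-h(j)=n+2\gamma+2.$$
After dividing $D$ by one of its nonzero fixed vectors, (\ref{num}) and (\ref{set}) hold. By Lemma 9, the space $\widetilde C$ maps the normalization of $B$ onto an irreducible nondegenerate curve $E\subset\PP^n$ of degree at most $n+\gamma$. This curve contains $\Gamma'$, because $\ev(\widetilde C)=C$.

Since $N>2\deg E$, every quadric through $\Gamma'$ contains $E$. Moreover, $E$ imposes at most $2\deg E+1<N$ conditions on quadrics. The uniformity of $R_2$ then shows that every quadric through $\Gamma'$ contains $\Gamma$. So $E$ and $\Gamma$ lie on the same quadrics, and
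\begin{equation}\label{quad}
h(2)\leq 2n+2\gamma+1<3n.
\end{equation}
An irreducible nondegenerate variety of dimension at least 2 imposes at least $(n+1)+n+(n-1)=3n$ conditions on quadrics, as two general hyperplane sections show. Hence $E$ is a component of the intersection of these quadrics.

It remains to prove that $\Gamma\subset E$. By transitivity, it suffices to show that $E$ equals each of its conjugates $E'$ over the original field $k$. Suppose that $E'\neq E$. Projection from any point $p\notin E$ is birational on $E$, since otherwise its image would be a nondegenerate curve of degree at most $(n+\gamma)/2<n-1$ in $\PP^{n-1}$. By Theorem 4, i), if $H$ is a general hyperplane through $p$, then any $n-1$ points of $E\cap H$ span $H$ together with $p$. The pairs $(p,H)$ with $p\in E'\cap H$ form an irreducible variety of dimension $n$. So, for a general $H$, the same holds for all $p\in E'\cap H$.

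Take $n$ points of $E\cap H$ as the coordinate points of $H$, with coordinates $x_1,\dots,x_n$. Then $x_1$ has no zeros on $E'\cap H$, and this set spans $H$. Hence the $2n-1$ quadrics $x_1^2,\dots,x_n^2,x_1x_2,\dots,x_1x_n$ are independent on $(E\cup E')\cap H$. It follows that $E\cup E'$ imposes at least $(n+1)+(2n-1)=3n$ conditions on quadrics. But $E'$, like $E$, lies on all the quadrics through $\Gamma$. This contradicts (\ref{quad}).\qed

\medskip
The case $j=1$ is the announced extension of Castelnuovo's lemma.

\head{Corollary 11.} {\it Let $\alpha\geq1$ and $n\geq6\alpha^2-1$. If $d\geq2n+2\alpha+1$ points in symmetric position span $\PP^n$ and impose at most $2n+\alpha$ conditions on quadrics, then they lie on an irreducible curve of degree at most $n+\alpha-1$.}

\head{Proof.} Apply Theorem 10 with $j=1$ and $\gamma=\alpha-1$, noting that $(2\alpha-1)(3\alpha-2)+2\leq6\alpha^2-1$.\qed

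\medskip
For the genus of a curve we need Theorem 10 in all degrees $j$. This gives our main result.

\head{Theorem 12.} {\it Let $\alpha\geq1$ and $r\geq6\alpha^2$. Let $Y\subset\PP^r$ be a reduced, irreducible, nondegenerate complex curve of degree $d\geq2r+2\alpha-1$ and arithmetic genus $g>\pi_\alpha(d,r)$. Then $Y$ lies on an irreducible surface of degree at most $r+\alpha-2$.}

\head{Proof.} We use the notation of Definition-Remark 1. Embed $Y$ in $\PP^{n'+1}$ by the complete linear series $H^0(\cO_Y(1))$, where $n'\geq n$. Let $\Gamma$ be the section by the generic hyperplane $H$, and let $h$ be its Hilbert function.

By Theorem 4, ii), and the hypothesis on $g$, some value of $h$ is smaller than the corresponding value of $h_\alpha$. Let $j+1$ be the first degree in which this happens. Then $j\geq1$, because $h(1)=n'+1\geq h_\alpha(1)$. Put
$$c=h(j+1)-h(j)-n,\qquad u=d-h(j+1)>0.$$
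We claim that $c\leq\alpha-1$ and $u\geq c+2$.

If $j<m$, then $h_\alpha(j+1)-h_\alpha(j)=n+\alpha$, so $c\leq\alpha-1$. Also, $u\geq d-h_\alpha(m)+1=\epsilon+\alpha+1\geq c+2$.

If $j=m$, then $u\geq\mu+1$, so $2u\geq\alpha+\epsilon-n+2$. From $d-h(m)\leq\alpha+\epsilon$ we get
$$c\leq\alpha+\epsilon-n-u\leq u-2.$$
Since $\epsilon\leq n+\alpha-1$, we also have $c\leq2\alpha-1-u$. Adding the two bounds on $c$ gives $c\leq\alpha-2$.

If $j>m$, then $d-h(j)\leq\mu\leq\alpha\leq n'$, and Lemma 5 gives $u=0$. So this case does not occur, and the claim is proved.

Let $\gamma=h(j+1)-h(j)-n'$. By Lemma 5 and the claim, $0\leq\gamma\leq c\leq\alpha-1$ and $u\geq\gamma+2$. Theorem 10 therefore applies to $\Gamma\subset H$. It yields an irreducible curve $E\supset\Gamma$, which is a component of the intersection of the quadrics through $\Gamma$, with
$$\deg E\leq n'+\gamma=n+c\leq r+\alpha-2.$$

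As $Y$ is now linearly normal, $H^1({\cal I}_Y(1))=0$. So every quadric of $H$ through $\Gamma$ is the restriction of a quadric through $Y$. Hence $E\subset\Sigma\cap H$ for some irreducible component $\Sigma$ of the intersection of the quadrics through $Y$. The variety $\Sigma$ is defined over $\bf C$ and $H$ is generic, so $\dim\Sigma\geq2$. By Bertini's theorem, $\Sigma\cap H$ is reduced and irreducible over $K$. It lies on all the quadrics through $\Gamma$, so it equals $E$. Thus $\Sigma$ is a surface of degree $\deg E$. The points of $\Gamma$ lie in no proper closed subset of $Y$ defined over $\bf C$, and therefore $Y\subset\Sigma$.

Finally, project back to $\PP^r$. The closure of the image of $\Sigma$ is irreducible, contains $Y$, and has degree at most $r+\alpha-2<d$. In particular it is not $Y$ itself, so it is a surface.\qed

\head{Corollary 13.} {\it For each $\alpha\geq 1$, the Eisenbud-Harris conjecture holds for all but finitely many pairs $(d,r)$.}

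\head{Proof.} By Theorem 12 and $[EH]$, Theorem 3.22, a counterexample must satisfy both $r<6\alpha^2$ and $d<d_0(r)$.\qed

\head{Remark 14.} i). The lower bound on the number of points in Corollary 11 provides $\gamma+2$ relations, and hence the inequality $\kappa<2(\gamma+1)$. This inequality is what excludes a sheaf of rank two in Lemma 7, and a second independent summand in Lemma 9.

ii). The quadratic bound on $r$ has a different source. Each of Lemmas 6 and 9 takes on the order of $\gamma$ steps of size $\kappa$. Our method does not reach the case where $\alpha$ is comparable to $r$.

iii). We have used symmetric position, which is what hyperplane sections of curves provide. We do not claim Corollary 11 for points that are only in uniform position.

\bigskip\bigskip\noindent
{\bf \huge References}

\bigskip\noindent
$[AM]$ \ J. Ahn and J. Migliore: {\it Some geometric results arising from the Borel fixed property}, J. Pure Appl. Algebra 209 (2007), 337-360.\\
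$[ACGH]$ \ E. Arbarello, M. Cornalba, P. Griffiths and J. Harris: {\it Geometry of Algebraic Curves, Vol. I}, Grundlehren der Math. Wiss. 267 (1985), Springer, New York.\\
$[BSZ]$ \ C. Bachoc, O. Serra and G. Z\'emor: {\it An analogue of Vosper's theorem for extension fields}, Math. Proc. Cambridge Philos. Soc. 163 (2017), 423-452.\\
$[BGM]$ \ A. Bigatti, A.V. Geramita and J. Migliore: {\it Geometric consequences of extremal behavior in a theorem of Macaulay}, Trans. Amer. Math. Soc. 346 (1994), 203-235.\\
$[Ci]$ \ C. Ciliberto: {\it Hilbert functions of finite sets of points and the genus of a curve in a projective space}, Space curves (Rocca di Papa, 1985), Lecture Notes in Math. 1266 (1987), 24-73, Springer, Berlin.\\
$[EGH]$ \ D. Eisenbud, M. Green and J. Harris: {\it Higher Castelnuovo theory}, Ast\'erisque 218 (1993), 187-202.\\
$[EH]$ \ J. Harris, with the collaboration of D. Eisenbud: {\it Curves in projective space}, S\'em. Math. Sup. 85 (1982), Presses de l'Universit\'e de Montr\'eal.\\
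$[Gr]$ \ M. Green: {\it Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. 1389 (1989), 76-86, Springer, Berlin.\\
$[Ha]$ \ Y.O. Hamidoune: {\it An isoperimetric method in additive theory}, J. Algebra 179 (1996), 622-630.\\
$[LM]$ \ M. Laurent and B. Mourrain: {\it A generalized flat extension theorem for moment matrices}, Arch. Math. 93 (2009), 87-98.\\
$[MZ]$ \ J. Migliore and F. Zanello: {\it The Hilbert functions which force the Weak Lefschetz Property}, J. Pure Appl. Algebra 210 (2007), 465-471.\\
$[MiZ]$ \ D. Mirandola and G. Z\'emor: {\it Critical pairs for the product Singleton bound}, IEEE Trans. Inform. Theory 61 (2015), 4928-4937.\\
$[Pe]$ \ I. Petrakiev: {\it A step in Castelnuovo theory via Gr\"obner bases}, J. Reine Angew. Math. 619 (2008), 49-73.\\
$[Pd]$ \ G. Petridis: {\it New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica 32 (2012), 721-733.

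\end{document}
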